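\documentclass{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage{thm-restate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Hy}{\mathbb H}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Confdim}{\operatorname{Confdim}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\pnz}{p_{\neq 0}}
\newcommand{\co}{\colon}

\begin{document}
\title{$\ell_p$--cohomology and the sphere at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In each dimension $n\geq 4$ we construct closed negatively curved Riemannian manifolds whose fundamental groups have nonzero first $\ell_p$--cohomology for $p$ arbitrarily close to $n-1$, while the conformal dimension of the sphere at infinity is arbitrarily large. In particular, the boundary of a hyperbolic group can be a sphere without having the combinatorial Loewner property. We also show that the $\ell_p$--equivalence relation on such a sphere can change arbitrarily many times as $p$ varies.
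\end{abstract}
\maketitle

\section{Introduction}

In his work on the large scale geometry of negatively curved manifolds, Pansu studied two numerical invariants: the conformal dimension of the sphere at infinity \cite{Pan89a}, and the exponent at which first $L^p$--cohomology begins to be nonzero \cite{Pan89b}. For a rank one symmetric space the two numbers agree. Both make sense for any non-elementary hyperbolic group $G$ (see \cite{Gro93}). We write $\Confdim(\partial G)$ for the Ahlfors regular conformal dimension, and $\pnz(G)$ for the critical exponent of continuous $\ell_p$--cohomology; the definitions are recalled in Section \ref{ss:lp}. Bourdon and Pajot \cite{BP03} showed that
\begin{equation}\label{eq:ineq}
\pnz(G)\leq \Confdim(\partial G),
\end{equation}
with equality when $\partial G$ is quasisymmetric to a Loewner space. Bourdon and Kleiner \cite{BK15} proved that equality already follows from the \emph{combinatorial Loewner property} of \cite{Kle06,BK13}, a discrete consequence of the Loewner condition.

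The inequality \eqref{eq:ineq} can be strict. Bourdon found examples among amalgamated products \cite{Bou04}, and Bourdon and Kleiner extended his construction \cite{BK15}. These results leave open the case that Pansu began with. Is \eqref{eq:ineq} an equality when $G$ is the fundamental group of a closed negatively curved manifold? Does a group boundary which is a sphere always have the combinatorial Loewner property? The second question is a weak higher-dimensional form of Cannon's conjecture, since by a theorem of Bonk and Kleiner \cite{BoK05} a hyperbolic group with $2$--sphere boundary acts geometrically on $\Hy^3$ exactly when its boundary is quasisymmetric to a Loewner space. To our knowledge no counterexample to either statement was known in any dimension. We show that both fail, by an arbitrarily large margin.

\begin{restatable}{theorem}{maintheorem}\label{thm:main}
Let $n\geq 4$, $\epsilon>0$ and $Q>0$. There is a closed Riemannian $n$--manifold of negative sectional curvature whose fundamental group $G$ satisfies
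\[ \pnz(G)\leq n-1+\epsilon \qquad\text{and}\qquad \Confdim(\partial G)\geq Q. \]
\end{restatable}

For a closed real hyperbolic $n$--manifold both invariants equal $n-1$. By uniformization and geometrization, the restriction $n\geq 4$ is therefore necessary, both in the theorem and in the following consequence.

\begin{cor}\label{cor:clp}
For every $d\geq 3$ there is a torsion-free hyperbolic group whose boundary is homeomorphic to $S^d$ and does not have the combinatorial Loewner property. This boundary is not quasisymmetric to any Ahlfors $q$--regular $q$--Loewner space, and its conformal dimension is not attained.
\end{cor}

For each $p$, the functions on $\partial G$ coming from $\ell_p$--cohomology define an equivalence relation $\sim_p$, in which two points are related if no such function separates them. Under the combinatorial Loewner property this relation has a single class below the conformal dimension, and is equality above it. In our examples the transition can have as many stages as we like.

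\begin{restatable}{theorem}{stages}\label{thm:stages}
Let $n\geq 4$ and $m\geq 1$. There are a closed Riemannian $n$--manifold of negative sectional curvature, with fundamental group $G$, and exponents $p_0<\cdots<p_m$, such that the relations $\sim_{p_0},\ldots,\sim_{p_m}$ on $\partial G\cong S^{n-1}$ are pairwise distinct and each has more than one class.
\end{restatable}

\begin{question}
Can infinitely many distinct relations $\sim_p$ occur for a single closed negatively curved manifold?
\end{question}

The manifolds are branched covers of arithmetic hyperbolic manifolds, as in the work of Gromov and Thurston \cite{GT87}. Our branch locus has normal crossings, a feature which appears in the complex hyperbolic examples of Zheng \cite{Zhe96} and Stover--Toledo \cite{ST22}. We arrange six pieces of the locus around a right-angled hexagon. The preimage of this hexagon is a Fuchsian building, whose conformal dimension grows with the order of branching. The main estimate is an upper bound for $\pnz$ which depends on how sparse the branch locus is, and not on the order of branching.

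\subsection{Outline}
Section \ref{sec:prelim} collects what we need about CAT$(-1)$ spaces, $\ell_p$--cohomology and Fuchsian buildings.

In Section \ref{sec:shadows} we build H\"older functions which are constant on the shadows of a sparse family of convex sets. Such a function can be transferred to any cover branched along the family, and the sheets hidden behind the branch locus contribute no energy (Proposition \ref{prop:transfer}).

In Section \ref{sec:manifolds} we construct the branched covers, locate the buildings, and smooth the metrics. The results above are deduced in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{CAT$(-1)$ spaces}
Our general reference is \cite{BH99}. Let $Y$ be a proper CAT$(-1)$ space with a basepoint $o$. We write $|x|=d(o,x)$ and
\[ (x|y)=\tfrac12\left(|x|+|y|-d(x,y)\right). \]
This product is $1$--Lipschitz in each variable, and $(x|y)\geq (x|w)$ whenever $w\in[o,y]$. Set
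\[ \rho(x,y)=e^{-(x|y)}\quad\text{for }x\neq y,\qquad \rho(x,x)=0. \]
Then $\rho$ is a metric on the set $Y$. Indeed, CAT$(-1)$ spaces are \emph{strongly hyperbolic} \cite{NS16}, which means that $e^{-(x|y)}\leq e^{-(x|z)}+e^{-(z|y)}$ for all $x,y,z$.

\begin{lemma}\label{lem:fellow}
If $0\leq t\leq (x|y)$, then the points of $[o,x]$ and $[o,y]$ at distance $t$ from $o$ are at distance at most $1$ from each other.
\end{lemma}
\begin{proof}
By comparison we may work in $\Hy^2$. Let $T=(x|y)$, which we may assume is positive, and let $\phi$ be the angle at $o$. The law of cosines gives
\[ \sin^2\frac{\phi}{2}=\frac{\sinh(|x|-T)\sinh(|y|-T)}{\sinh|x|\,\sinh|y|}\leq e^{-2T}. \]
The distance $s$ in question satisfies $\sinh(s/2)=\sinh(t)\sin(\phi/2)\leq 1/2$, so $s\leq 1$.
\end{proof}

\begin{definition}
Let $W\subset Y$ be nonempty, closed and convex. The \emph{shadow} $\Sh(W)$ is the set of $y\in Y$ such that $[o,y]$ contains a point at distance at most $2$ from $W$. We write $z_W$ for the point of $W$ nearest to $o$, and put $r_W=15e^{-|z_W|}$.
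\end{definition}

\begin{lemma}\label{lem:shadow}
Every $y\in \Sh(W)$ satisfies $\rho(z_W,y)\leq r_W$.
\end{lemma}
\begin{proof}
Write $z=z_W$, and choose $w\in[o,y]$ and $v\in W$ with $d(v,w)\leq 2$. The angle at $z$ between $o$ and $v$ is at least $\pi/2$, when it is defined. Hence $\cosh|v|\geq\cosh|z|\cosh d(z,v)$, and so $|v|\geq |z|+d(z,v)-\log 4$. It follows that
\[ (z|y)\geq (z|w)\geq (z|v)-2\geq |z|-\log 2-2. \]
Since $2e^2<15$, the lemma follows.
\end{proof}

We will also use two standard facts. A closed, connected, locally convex subset of a complete CAT$(-1)$ space is convex \cite[II.4.14]{BH99}. A complete CAT$(-1)$ space which is a topological manifold is \emph{geodesically complete}, meaning that every geodesic segment extends to a line \cite[II.5.12]{BH99}.

\subsection{$\ell_p$--cohomology and conformal dimension}\label{ss:lp}
Let $G$ be a one-ended hyperbolic group with a finite generating set $\mc S$, and let $p\geq 1$. The \emph{$p$--energy} of $f\co G\to\R$ is
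\[ \sum_{g\in G}\sum_{s\in \mc S}|f(gs)-f(g)|^p. \]
The first $\ell_p$--cohomology of $G$ is the space of functions of finite $p$--energy, modulo $\ell_p(G)$ and the constants.

\begin{definition}
Let $A_p(\partial G)$ be the set of restrictions to $\partial G$ of continuous functions on $G\cup\partial G$ having finite $p$--energy. For $\xi,\eta\in\partial G$, write $\xi\sim_p\eta$ if $u(\xi)=u(\eta)$ for all $u\in A_p(\partial G)$. Finally, let
\[ \pnz(G)=\inf\{p\geq 1\mid A_p(\partial G)\text{ contains a nonconstant function}\}. \]
\end{definition}

A function of finite $p$--energy with nonconstant boundary values represents a nonzero cohomology class. The upper bound in Theorem \ref{thm:main} therefore holds for the critical exponent of ordinary $\ell_p$--cohomology as well.

The \emph{conformal dimension} $\Confdim(\partial G)$ is the infimum of the Hausdorff dimensions of the Ahlfors regular metrics on $\partial G$ which are quasisymmetric to a visual metric. The combinatorial Loewner property asks that the combinatorial modulus of the curves joining two continua be controlled, above and below and at all small scales, by the relative distance of the continua. We refer to \cite{BK13} for the definition. We use it only through the following results.

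\begin{theorem}\label{thm:known}
Let $G$ be a one-ended hyperbolic group.
\begin{enumerate}
\item \cite{BP03,BK15} If $p>\Confdim(\partial G)$, then $A_p(\partial G)$ separates the points of $\partial G$.
\item \cite{BK15} If $\partial G$ has the combinatorial Loewner property, then $\pnz(G)=\Confdim(\partial G)$.
\item \cite{BK13} If $\partial G$ is quasisymmetric to an Ahlfors $q$--regular $q$--Loewner space with $q>1$, then it has the combinatorial Loewner property.
\item \cite{BoK05} If $q=\Confdim(\partial G)>1$ is attained by an Ahlfors regular metric, then this metric is $q$--Loewner.
\end{enumerate}
\end{theorem}

\subsection{Fuchsian buildings}
For $k\geq 3$, let $I_{6,k}$ be Bourdon's building \cite{Bou97}. It is the unique simply connected polygonal complex in which the faces are hexagons, two distinct faces share at most an edge or a vertex, and each vertex link is the complete bipartite graph $K_{k,k}$. With regular right-angled hyperbolic faces it is CAT$(-1)$, and the graph product $H_k$ of six copies of $\Z/k$ over a $6$--cycle acts on it geometrically.

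\begin{theorem}\cite{Bou97,BP99}\label{thm:building}
The boundary of $I_{6,k}$ has conformal dimension
\[ Q(k)=1+\frac{\log(k-1)}{\log(2+\sqrt3)}, \]
and is quasisymmetric to an Ahlfors $Q(k)$--regular $Q(k)$--Loewner space.
\end{theorem}

\begin{cor}\label{cor:building}
Suppose $I_{6,k}$ embeds quasi-isometrically in a one-ended hyperbolic group $G$, with limit set $\Lambda$. Then $\Lambda$ lies in a single $\sim_p$--class for every $p<Q(k)$. In particular $\Confdim(\partial G)\geq Q(k)$.
\end{cor}
\begin{proof}
A quasi-isometric embedding $H_k\to G$ sends the edges of a Cayley graph to paths of bounded length, and each edge of the Cayley graph of $G$ lies on boundedly many of these paths. So pulling back preserves finiteness of $p$--energy, and maps $A_p(\partial G)$ into $A_p(\partial H_k)$. By Theorem \ref{thm:building} and parts (2) and (3) of Theorem \ref{thm:known}, the latter space consists of constants when $p<Q(k)$. The last assertion follows from part (1).
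\end{proof}

\section{Functions which are constant on shadows}\label{sec:shadows}
The idea of producing $\ell_p$--cohomology from functions which are constant on a family of subspaces goes back to the amalgam constructions of \cite{Bou04,BK15}. Here the subspaces are allowed to intersect, and we need to lose almost nothing in the exponent.

Throughout this section we fix $\alpha\in(0,1)$ and an integer $N\geq 1$. Choose $\lambda\in(0,1/12]$ so that $2\lambda\leq\lambda^\alpha$, and set
\begin{equation}\label{eq:R}
R=R(\alpha,N)=6+4N\log(1/\lambda).
\end{equation}

\subsection{Flattening a Lipschitz function}

\begin{lemma}\label{lem:flatten}
Let $(Z,\rho)$ be a metric space of diameter at most $1$. For each integer $t\geq 1$, let $Z_t\subset Z$ be a set whose distinct points are at distance at least $12\lambda^t$. Let $F_0\co Z\to\R$ be $1$--Lipschitz. Then there is a function $F\co Z\to \R$ such that
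\begin{enumerate}
\item $|F-F_0|\leq 1/5$;
\item $|F(x)-F(y)|\leq 2\lambda^{-1}\rho(x,y)^\alpha$ for all $x,y$; and
\item for every $t\geq 1$ and $z\in Z_t$, the function $F$ is constant on the closed ball of radius $\lambda^t$ about $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
We define $2^t$--Lipschitz functions $F_t$ inductively. Suppose $F_{t-1}$ is given. For $z\in Z_t$, let $F^z(x)$ be the point nearest to $F_{t-1}(x)$ in the closed interval with center $F_{t-1}(z)$ and radius
\[ 2^t\max\{0,\rho(x,z)-2\lambda^t\}. \]
The function $F^z$ is the median of three $2^t$--Lipschitz functions, so it is $2^t$--Lipschitz. It is constant on the closed ball of radius $2\lambda^t$ about $z$. From $|F_{t-1}(x)-F_{t-1}(z)|\leq 2^{t-1}\rho(x,z)$ we see that $F^z(x)=F_{t-1}(x)$ when $\rho(x,z)\geq 4\lambda^t$, and that $|F^z-F_{t-1}|\leq(2\lambda)^t$ everywhere.

The balls of radius $4\lambda^t$ about the points of $Z_t$ are disjoint. Let $F_t$ equal $F^z$ on the ball about $z$, and equal $F_{t-1}$ off these balls. If $x$ and $y$ lie in two different balls, then $\rho(x,y)\geq4\lambda^t$, and
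\[ |F_t(x)-F_t(y)|\leq 2^{t-1}\rho(x,y)+2(2\lambda)^t\leq 2^t\rho(x,y). \]
On any other pair of points, $F_t$ agrees with $F_{t-1}$ or with a single $F^z$. Thus $F_t$ is $2^t$--Lipschitz.

Since $\sum_{t\geq1}(2\lambda)^t\leq 1/5$, the $F_t$ converge uniformly to a function $F$ satisfying (1). If $\lambda^{t+1}<\rho(x,y)\leq\lambda^t$ with $t\geq 0$, then
\[ |F(x)-F(y)|\leq (2\lambda)^t+2\sum_{u>t}(2\lambda)^u\leq 2\lambda^{\alpha t}\leq 2\lambda^{-1}\rho(x,y)^\alpha, \]
which is (2).

For (3), fix $z\in Z_t$. For $u\geq t$ let $B_u$ be the closed ball about $z$ of radius
\[ 2\lambda^t-4\sum_{t<v\leq u}\lambda^v . \]
This radius is at least $\lambda^t$, so it suffices to show that $F_u$ is constant on $B_u$. We know this for $u=t$. Suppose it holds for $u-1$, and let $x\in B_u$. If $x$ is within $4\lambda^u$ of some $z'\in Z_u$, then $z'\in B_{u-1}$. So $F_{u-1}(x)=F_{u-1}(z')$, and the definition gives $F_u(x)=F_{u-1}(x)$. If there is no such $z'$, the same equality holds. Hence $F_u=F_{u-1}$ on $B_u$.
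\end{proof}

\subsection{Sparse families}

\begin{definition}
A family $\mc W$ of nonempty closed convex subsets of $Y$ is \emph{$(N,R)$--sparse} if it can be divided into at most $N$ \emph{types}, so that distinct members of the same type are at distance greater than $R$. We write $|\mc W|$ for the union of its members.
\end{definition}

A sparse family is locally finite, so $|\mc W|$ is closed.

\begin{lemma}\label{lem:constant}
Let $\mc W$ be an $(N,R)$--sparse family in a proper CAT$(-1)$ space $Y$, with $R$ as in \eqref{eq:R}. Suppose that $d(o,|\mc W|)>R$, and let $\ell\co\R\to Y$ be a geodesic line with $\ell(0)=o$. There is a function $F\co Y\to\R$ which is constant on $\Sh(W)$ for each $W\in\mc W$, satisfies
\[ |F(x)-F(y)|\leq 2\lambda^{-1}e^{-\alpha(x|y)}, \]
and has different limits at the two ends of $\ell$.
\end{lemma}
\begin{proof}
Number the types $0,\ldots,N-1$. For each $W\in \mc W$ we have $r_W\leq 15e^{-R}\leq\lambda^N$, so there is a unique $i\geq 1$ with
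\[ \lambda^{(i+1)N}<r_W\leq\lambda^{iN}. \]
If $W$ has type $a$, we put $z_W$ into the set $Z_t$, where $t=iN-a$. By Lemma \ref{lem:shadow}, the shadow of $W$ lies in the closed $\rho$--ball of radius $\lambda^t$ about $z_W$.

We check that $Z_t$ is $12\lambda^t$--separated. The number $t$ determines both $i$ and $a$. So if distinct sets $W,W'$ give the same $t$, then $d(z_W,z_{W'})>R$, while $|z_W|$ and $|z_{W'}|$ are less than $\log 15+(i+1)N\log(1/\lambda)$. Since $\log 15<3$, we obtain
\[ (z_W|z_{W'})<\log 15+(i+1)N\log(1/\lambda)-R/2<(i-1)N\log(1/\lambda). \]
Therefore $\rho(z_W,z_{W'})>\lambda^{(i-1)N}\geq 12\lambda^t$.

The points $\ell(-s)$ are $\rho$--Cauchy as $s\to\infty$, so $F_0(y)=\lim_{s\to\infty}\rho(y,\ell(-s))$ is a $1$--Lipschitz function on $(Y,\rho)$. For $s\geq 0$ it satisfies $F_0(\ell(s))=1$ and $F_0(\ell(-s))=e^{-s}$. Let $F$ be given by Lemma \ref{lem:flatten}. By the H\"older estimate $F$ has limits at both ends of $\ell$, and they differ by at least $3/5$.
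\end{proof}

\subsection{Passing to a branched cover}
Say that $Y$ has \emph{growth at most $h$} if there is a constant $C$ such that, for all $r\geq 0$, the ball of radius $r$ about $o$ is covered by at most $Ce^{hr}$ sets of diameter at most $1$. For example $\Hy^n$ has growth at most $n-1$. Any proper geodesic space with a geometric group action has growth at most $h$ for some $h$.

The point of the next proposition is that the range of $p$ is determined by $Y$, whatever the growth of $X$.

\begin{prop}\label{prop:transfer}
Let $X$ and $Y$ be proper, geodesically complete CAT$(-1)$ spaces. Suppose that a one-ended group $G$ acts geometrically on $X$, and that $Y$ has growth at most $h$. Let $\mc W$ be an $(N,R)$--sparse family in $Y$, with $R$ as in \eqref{eq:R}. Let $\pi\co X\to Y$ be a $1$--Lipschitz map which restricts to a locally isometric covering map over $Y\setminus|\mc W|$.

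Let $\tilde\ell$ be a geodesic line in $X$ through a point $\tilde o$ with $d(\pi(\tilde o),|\mc W|)>R$. Then the endpoints of $\tilde\ell$ are not $\sim_p$--equivalent for any $p>h/\alpha$.
\end{prop}
\begin{proof}
We use the basepoints $\tilde o=\tilde\ell(0)$ and $o=\pi(\tilde o)$. Let $(t_-,t_+)$ be the maximal interval containing $0$ on which $\pi\circ\tilde\ell$ avoids $|\mc W|$. On this interval $\pi\circ\tilde\ell$ is a local geodesic, hence a geodesic. Extend it to a line $\ell$ in $Y$, and let $F$ be the function given by Lemma \ref{lem:constant}.

For $x\in X$, let $x^*$ be the first point of $[\tilde o,x]$ which maps into $|\mc W|$, and let $x^*=x$ if there is none. Then $\pi$ maps $[\tilde o,x^*]$ isometrically onto $[o,\pi(x^*)]$. Define
\[ f(x)=F(\pi(x^*)). \]
If $t_+$ is finite and $\ell(t_+)\in W\in\mc W$, then $\ell([t_+,\infty))\subset\Sh(W)$. The same holds at the other end. So $f\circ\tilde\ell=F\circ\ell$, and $f$ has different limits at the two ends of $\tilde\ell$.

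Let $U$ be the set of $w\in X$ such that every point of $\pi([\tilde o,w])$ is at distance greater than $1$ from $|\mc W|$. We first show that $f$ only varies along $U$. Let $x,x'\in X$, let $T=(x|x')$, and let $c,c'$ be the unit speed geodesics from $\tilde o$ to $x$ and $x'$. By Lemma \ref{lem:fellow}, $d(c(t),c'(t))\leq 1$ for $t\leq T$.

Suppose that $c(T)$ and $c'(T)$ do not both lie in $U$. Let $t\leq T$ be the first time at which $\pi\circ c$ or $\pi\circ c'$ comes within distance $1$ of some $W\in\mc W$. Neither path has met $|\mc W|$ before this time, and both $\pi(c(t))$ and $\pi(c'(t))$ are within distance $2$ of $W$. Thus $\pi(x^*)$ and $\pi(x'^*)$ lie in $\Sh(W)$, and $f(x)=f(x')$. In particular,
\begin{equation}\label{eq:support}
f(x)\neq f(x')\quad\text{implies}\quad c(T)\in U.
\end{equation}
If $c(T)$ and $c'(T)$ both lie in $U$, then their images lie on $[o,\pi(x^*)]$ and $[o,\pi(x'^*)]$, at distance $T$ from $o$ and at most $1$ from each other. So $(\pi(x^*)|\pi(x'^*))\geq T-1/2$. In either case,
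\begin{equation}\label{eq:holder}
|f(x)-f(x')|\leq 4\lambda^{-1}e^{-\alpha(x|x')}.
\end{equation}
It follows that $g\mapsto f(g\tilde o)$ extends continuously to $G\cup\partial G$, and that the extension separates the endpoints of $\tilde\ell$. It remains to bound its energy.

We claim that
\begin{equation}\label{eq:inject}
w,w'\in U\text{ and }d(\pi(w),\pi(w'))\leq 1\quad\text{imply}\quad d(w,w')\leq 1.
\end{equation}
Parametrize $[o,\pi(w)]$ and $[o,\pi(w')]$ by $[0,1]$ at constant speed. By convexity of the metric, corresponding points are at distance at most $1$. Joining them by geodesics gives a disk in the closed $1$--neighborhood of $[o,\pi(w)]$, and this neighborhood misses $|\mc W|$. So the disk lifts to $X$, with $o$ lifting to $\tilde o$. Two of its sides lift to $[\tilde o,w]$ and $[\tilde o,w']$. The third lifts to a path of length at most $1$ from $w$ to $w'$, which proves \eqref{eq:inject}.

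Let $D=\max_{s\in\mc S}|s\tilde o|$. Call $g\in G$ \emph{active} if $f(gs\tilde o)\neq f(g\tilde o)$ for some $s\in\mc S$. Since $(g\tilde o|gs\tilde o)\geq|g\tilde o|-D$, it follows from \eqref{eq:support} that for each active $g$ there is a point $w_g\in U\cap[\tilde o,g\tilde o]$ with $d(w_g,g\tilde o)\leq D$. Cover the ball of radius $r$ about $o$ by at most $Ce^{hr}$ sets of diameter at most $1$. If $\pi(w_g)$ and $\pi(w_{g'})$ lie in the same set, then $d(g\tilde o,g'\tilde o)\leq 2D+1$ by \eqref{eq:inject}. As $G$ acts properly, there is a constant $C'$ such that at most $C'e^{hr}$ active elements satisfy $|g\tilde o|\leq r$. By \eqref{eq:holder}, the $p$--energy is at most a constant multiple of
\[ \sum_{r=0}^\infty e^{hr}e^{-\alpha pr}, \]
which is finite for $p>h/\alpha$.
\end{proof}

\section{Branched covers containing buildings}\label{sec:manifolds}
In this section we fix integers $n\geq 4$ and $m\geq 1$, and a number $R\geq 3$.

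\subsection{An arrangement in $\Hy^n$}\label{ss:arrangement}
Let $K=\Q(\sqrt2)$ and $\mc O=\Z[\sqrt2]$. Let $\langle\cdot,\cdot\rangle$ be the bilinear form on $\R^{n+1}$ associated to
\[ q=-\sqrt2\,x_0^2+x_1^2+\cdots+x_n^2, \]
and use it to define the hyperboloid model of $\Hy^n$. The Galois conjugate of $q$ is positive definite. Hence $q$ has no nontrivial zero over $K$, and $\mathrm{SO}^+(q,\mc O)$ is a cocompact lattice. A vector $u$ with $q(u)>0$ determines a hyperplane $u^\perp\subset\Hy^n$, and
\begin{equation}\label{eq:dist}
\cosh d(u^\perp,v^\perp)=\max\left\{1,\frac{|\langle u,v\rangle|}{\sqrt{q(u)q(v)}}\right\}.
\end{equation}

Let $\Hy^2\subset\Hy^n$ be the plane on which $x_3,\ldots,x_n$ vanish. We choose right-angled hexagons $D_0,\ldots,D_m$ in $\Hy^2$, with the sides of $D_j$ lying on lines $L_{j,a}$ indexed cyclically by $a\in\Z/6$, so that the following hold.
\begin{enumerate}
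\item Each $D_j$ has diameter less than $3$, and $d(L_{j,a},L_{j,b})>1$ unless $b\in\{a-1,a,a+1\}$.
\item If $i\neq j$, then $d(L_{i,a},L_{j,b})>R$.
\item $L_{j,a}=\Hy^2\cap e_{j,a}^\perp$ for some vector $e_{j,a}\in\mc O^3\times\{0\}$.
\end{enumerate}
This is possible. The regular right-angled hexagon satisfies (1). We obtain (2) by translating it far along a geodesic which shares no endpoint with the six lines. For (3), perturb three alternate lines of each hexagon so that their normals are defined over $K$. The other three lines are their common perpendiculars, so they are then defined over $K$ as well, and we clear denominators.

Let $\nu_a$ be the standard basis vector in the $x_3$--direction if $a$ is odd, and in the $x_4$--direction if $a$ is even. This is where we use $n\geq 4$. Define the codimension two subspaces
\[ V_{j,a}=e_{j,a}^\perp\cap\nu_a^\perp. \]
Note that $V_{j,a}\cap\Hy^2=L_{j,a}$. We say that two codimension two subspaces \emph{cross} if they intersect and their normal planes are orthogonal. Thus $V_{j,a}$ crosses $V_{j,a\pm1}$.

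The next lemma is a congruence argument of the kind used by Millson \cite{Mil76}.

\begin{lemma}\label{lem:congruence}
Let $E$ be the finite set of all the vectors $e_{j,a}$ and $\nu_a$. There is a torsion-free finite index subgroup $\Gamma<\mathrm{SO}^+(q,\mc O)$ with the following property. If $\gamma\in\Gamma$, $u,v\in E$ and $d(\gamma u^\perp,v^\perp)\leq R$, then $\langle\gamma u,v\rangle=\langle u,v\rangle$. If moreover $u=v$, then $\gamma u=u$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the principal congruence subgroup of level $P$, where $P$ is a large integer. It is torsion-free. The number $\delta=\langle\gamma u,v\rangle-\langle u,v\rangle$ lies in $P\mc O$. By \eqref{eq:dist}, $|\delta|$ is bounded in terms of $E$ and $R$. The Galois conjugate of $\gamma$ preserves a positive definite form, so the conjugate of $\delta$ is bounded in terms of $E$. A nonzero element of $P\mc O$ has field norm at least $P^2$ in absolute value. So $\delta=0$ once $P$ is large enough. If $u=v$, this gives $q(\gamma u-u)=0$, and hence $\gamma u=u$.
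\end{proof}

Fix such a $\Gamma$, and let $\mc V$ be the set of all $\Gamma$--translates of the $V_{j,a}$. A translate of $V_{j,a}$ is said to have \emph{type} $(j,a)$ and \emph{index} $j$.

\begin{cor}\label{cor:arrangement}
Suppose $V,V'\in\mc V$ have types $(i,a)$ and $(j,b)$, and that $d(V,V')\leq R$. Then $i=j$, and one of the following holds:
\begin{enumerate}
\item $b=a$ and $V=V'$;
\item $b=a\pm1$ and $V$ crosses $V'$;
\item $b\notin\{a-1,a,a+1\}$ and $d(V,V')>1$.
\end{enumerate}
\end{cor}
\begin{proof}
We may assume that $V=\gamma V_{i,a}$ and $V'=V_{j,b}$. Lemma \ref{lem:congruence} applies to each of the four pairs with $u\in\{e_{i,a},\nu_a\}$ and $v\in\{e_{j,b},\nu_b\}$. By \eqref{eq:dist},
\[ d(V,V')\geq d(\gamma e_{i,a}^\perp,e_{j,b}^\perp)=d(L_{i,a},L_{j,b}). \]
This gives $i=j$, and the inequality in (3). If $b=a$, then $\gamma$ fixes $e_{j,a}$ and $\nu_a$. If $b=a\pm1$, then the four normal vectors are mutually orthogonal. They span a positive definite subspace, so the four hyperplanes have a common point, and $V$ crosses $V'$.
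\end{proof}

In particular types are well defined, and $\mc V$ is locally finite. A hexagon has no three pairwise adjacent sides. So any point of $\Hy^n$ is within distance $1/2$ of at most two members of $\mc V$, and if there are two, they cross.

Let $M_0=\Gamma\backslash\Hy^n$. The image $S_{j,a}$ of $V_{j,a}$ is a closed, connected, embedded submanifold of $M_0$. We write $S_j=\bigcup_aS_{j,a}$ and $S=\bigcup_jS_j$.

\subsection{The branched covers}

\begin{lemma}\label{lem:bounds}
For each type $(j,a)$ there are a finite cover $M'\to M_0$ and a compact, embedded, two-sided hypersurface in $M'$ whose boundary is a nonempty union of components of the preimage of $S_{j,a}$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:congruence}, the image $\Sigma$ of $\nu_a^\perp$ is a closed, embedded, two-sided hypersurface in $M_0$, and $S_{j,a}$ is a two-sided hypersurface in $\Sigma$. If it separates $\Sigma$, we are done.

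Otherwise, let $\Sigma'\to\Sigma$ be the connected double cover given by the mod $2$ intersection number with $S_{j,a}$. The two lifts of $S_{j,a}$ together bound a submanifold of $\Sigma'$. By Bergeron, Haglund and Wise \cite{BHW11}, geometrically finite subgroups of arithmetic hyperbolic lattices defined by quadratic forms are separable. So there is a finite index subgroup $\Gamma'<\Gamma$ with $\Gamma'\cap\pi_1\Sigma=\pi_1\Sigma'$. Then $\Sigma'$ embeds in $M'=\Gamma'\backslash\Hy^n$.
\end{proof}

Let $\mathbf k=(k_0,\ldots,k_m)$ be a tuple of positive integers. Let $\Pi=\pi_1(M_0\setminus S)$, let $\mu_{j,a}\in\Pi$ be a meridian of $S_{j,a}$, and let $N_{\mathbf k}$ be the normal closure of the elements $\mu_{j,a}^{k_j}$. If $O$ is a small ball about a point of $S_j$, then $\pi_1(O\setminus S)$ is free abelian on one or two meridians. We call it a \emph{local group} of index $j$.

\begin{lemma}\label{lem:cover}
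There is a finite index normal subgroup $\Pi_{\mathbf k}<\Pi$ such that, for every local group $A$ of index $j$, the kernel of $A\to\Pi/\Pi_{\mathbf k}$ is $k_jA$.
\end{lemma}
\begin{proof}
Fix a type $(j,a)$. Let $M'$ be as in Lemma \ref{lem:bounds}, let $T\subset M'$ be the hypersurface, and let $S'$ be the preimage of $S$. Intersection number with $T$ defines a homomorphism $\pi_1(M'\setminus S')\to\Z/k_j$. It takes the values $\pm1$ on meridians of $\partial T$. It vanishes on the other meridians of $S'$, since these bound disks disjoint from $\partial T$. Its kernel is a finite index subgroup of $\Pi$. Let $\Pi_{\mathbf k}$ be the intersection of all conjugates of these kernels, over all types.

Every lift to $M'$ of a loop in a local group is closed. It follows from the above values that $\Pi_{\mathbf k}$ contains $N_{\mathbf k}$. Conversely, consider a loop in the local group at $x\in S_{j,a}$ which belongs to $\Pi_{\mathbf k}$. Lift it near a point of $\partial T$ lying over $x$. The intersection number of the lift with $T$ is, up to sign, the coefficient of the meridian of $S_{j,a}$ in the loop. So this coefficient is divisible by $k_j$. The same argument applies to the second type through $x$, if there is one.
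\end{proof}

Give the cover of $M_0\setminus S$ corresponding to $\Pi_{\mathbf k}$ the path metric lifted from $M_0$, and let $M_{\mathbf k}$ be its metric completion. By Lemma \ref{lem:cover}, near a point over $S_j$ the map $M_{\mathbf k}\to M_0$ multiplies the polar angle by $k_j$ in each of one or two orthogonal normal planes. So $M_{\mathbf k}$ is a closed topological $n$--manifold. Let $X_{\mathbf k}$ be its universal cover, and let $G_{\mathbf k}=\pi_1M_{\mathbf k}$. Note that $X_{(1,\ldots,1)}=\Hy^n$.

\begin{lemma}\label{lem:cat}
The space $X_{\mathbf k}$ is proper, geodesically complete and CAT$(-1)$.
\end{lemma}
\begin{proof}
Let $C$ be a circle of length $2\pi k_j$. A small ball about a point over $S_j$ is a ball in the hyperbolic cone over one of the spherical joins $\mathbb S^{n-3}*C$ or $\mathbb S^{n-5}*C*C$, where $\mathbb S^{-1}=\emptyset$. These joins are CAT$(1)$, so the cones are CAT$(-1)$ \cite[II.3.14, II.3.15]{BH99}. The Cartan--Hadamard theorem shows that $X_{\mathbf k}$ is CAT$(-1)$. It is proper because $M_{\mathbf k}$ is compact, and geodesically complete because it is a manifold.
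\end{proof}

\begin{lemma}\label{lem:projection}
Let $J\subset\{0,\ldots,m\}$, and let $\mathbf k'$ be obtained from $\mathbf k$ by replacing $k_j$ with $1$ for each $j\in J$. There is a $1$--Lipschitz map $X_{\mathbf k}\to X_{\mathbf k'}$, commuting with the projections to $M_0$, which is a locally isometric covering map away from the points lying over $\bigcup_{j\in J}S_j$.
\end{lemma}
\begin{proof}
The meridians of the branch locus in $M_{\mathbf k}$ are the $\Pi$--conjugates of the elements $\mu_{j,a}^{\pm k_j}$. Thus $G_{\mathbf k}=\Pi_{\mathbf k}/N_{\mathbf k}$, and $X_{\mathbf k}$ is the completion of the cover of $M_0\setminus S$ corresponding to $N_{\mathbf k}$. The inclusion $N_{\mathbf k}\subset N_{\mathbf k'}$ gives a covering map, which extends to a $1$--Lipschitz map of the completions. Let $O\subset M_0$ be a small ball about a point outside $\bigcup_{j\in J}S_j$. By Lemma \ref{lem:cover}, the components of the preimages of $O$ in $X_{\mathbf k}$ and in $X_{\mathbf k'}$ are all copies of the same finite branched cover of $O$. So each component in $X_{\mathbf k}$ maps isometrically onto one in $X_{\mathbf k'}$.
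\end{proof}

In particular each $X_{\mathbf k}$ is a branched cover of $\Hy^n$.

\subsection{The buildings}

\begin{prop}\label{prop:building}
Suppose $k_j\geq 3$, and let $B$ be a component of the preimage of $D_j$ in $X_{\mathbf k}$. Then $B$ is convex, and is bi-Lipschitz equivalent to $I_{6,k_j}$. Every vertex of $B$ lies on a geodesic line contained in $B$.
\end{prop}
\begin{proof}
Write $k=k_j$. A member of $\mc V$ which meets $D_j$ is within distance $3\leq R$ of each $V_{j,a}$. By Corollary \ref{cor:arrangement} it is one of the $V_{j,a}$. Thus the branch locus meets $D_j$ exactly in its six sides, and $B$ is a union of copies of $D_j$.

Let $C$ be a circle of length $2\pi k$, and let $P\subset C$ consist of $k$ equally spaced points. At a point over the interior of a side, the link of $B$ is the subset $\mathbb S^0*P$ of $\mathbb S^{n-3}*C$. At the vertex $L_{j,a}\cap L_{j,a+1}$, the hexagon is tangent to a quadrant spanned by multiples of $e_{j,a}$ and $e_{j,a+1}$. These vectors lie in the normal planes of $V_{j,a}$ and $V_{j,a+1}$ respectively. So at a point over this vertex, the link of $B$ is the subset $P*P$ of $\mathbb S^{n-5}*C*C$.

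Distinct points of $P$ are at distance greater than $\pi$, so the Euclidean cone on $P$ is convex in the Euclidean cone on $C$. The Euclidean cone on a join is the product of the cones. Hence both links above are $\pi$--convex, and $B$ is locally convex. It is closed and connected, so it is convex.

In particular $B$ is simply connected. Its faces are convex, so two of them share at most an edge or a vertex. Its vertex links are $P*P=K_{k,k}$. Therefore $B$ is isomorphic to $I_{6,k}$ as a polygonal complex, and the isomorphism can be taken bi-Lipschitz. Finally, an edge arriving at a vertex can be continued by an edge at distance $\pi$ from it in the link. Repeating this in both directions gives a geodesic line in $B$.
\end{proof}

\subsection{Smoothing the metric}
We use the warping function of Gromov and Thurston \cite{GT87}, applying it simultaneously to the subspaces which cross.

\begin{prop}\label{prop:smooth}
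The manifold $M_{\mathbf k}$ has a smooth structure and a Riemannian metric of negative sectional curvature.
\end{prop}
\begin{proof}
For each $k\geq 1$ choose a smooth function $\sigma=\sigma_k$ on $[0,\infty)$ such that $\sigma(r)=\sinh r$ near $0$, $\sigma(r)=k\sinh r$ for $r\geq1/2$, and $\sigma''>0$ on $(0,\infty)$. Such a convex interpolation exists because the slope of the chord lies strictly between the slopes at the ends:
\[ 1<2k\sinh(1/2)<k\cosh(1/2). \]
Put $\tau(r)=\sigma'(r)\tanh(r)/\sigma(r)$. The functions $\sigma''/\sigma$ and $\tau$ are positive on $(0,\infty)$, and equal $1$ near $0$ and for $r\geq 1/2$. So they have a positive lower bound.

For $V\in\mc V$ of index $j$, let $r_V$ be the distance to $V$, let $\theta_V$ be the polar angle about $V$, and let $k_V=k_j$. On the complement of the arrangement, consider the $\Gamma$--invariant tensor
\[ g=g_{\Hy^n}+\sum_{V\in\mc V}\left(\frac{\sigma_{k_V}(r_V)^2}{k_V^2}-\sinh^2r_V\right)d\theta_V^2 . \]
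It descends to $M_0\setminus S$ and lifts to the complement of the branch locus in $M_{\mathbf k}$.

Near any point at most two summands are nonzero. If there are two, they come from crossing subspaces $V,V'$ with the same value of $k$. We treat this case; for a single summand, omit the primed terms and replace the quadrant below by a half-space of $\Hy^{n-1}$. The quotient of $\Hy^n$ by the rotations about $V$ and $V'$ is a quadrant $\Omega\subset\Hy^{n-2}$ bounded by two orthogonal hyperplanes. The functions $r=r_V$ and $r'=r_{V'}$ are the distances to these hyperplanes, and
\[ g_{\Hy^n}=g_\Omega+\sinh^2r\,d\theta_V^2+\sinh^2r'\,d\theta_{V'}^2. \]
On the branched cover we use the angles $\phi=\theta_V/k$ and $\phi'=\theta_{V'}/k$, each of which increases by $2\pi$ around the corresponding meridian. Then
\begin{equation}\label{eq:warped}
g=g_\Omega+\sigma(r)^2d\phi^2+\sigma(r')^2d\phi'^2.
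\end{equation}
Regarding $\phi$ and $\phi'$ as ordinary polar angles gives charts from $M_{\mathbf k}$ to $\Hy^n$. Two such charts differ by an isometry and by rescaling angles about axes which the overlap does not meet, so they define a smooth structure. Since $\sigma=\sinh$ near $0$, the tensor \eqref{eq:warped} extends to a smooth Riemannian metric in these charts.

It remains to compute the curvature away from the axes. Write $\psi=\sigma(r)$ and $\psi'=\sigma(r')$, and let $e,e'$ be the unit vectors in the two angular directions. The curvature operator of a doubly warped product preserves the decomposition
\[ \Lambda^2T\Omega\ \oplus\ (T\Omega\wedge e)\ \oplus\ (T\Omega\wedge e')\ \oplus\ \R(e\wedge e'), \]
and on the four summands it is given by
\[ -1,\qquad -\frac{\Hess\psi}{\psi},\qquad -\frac{\Hess\psi'}{\psi'},\qquad -\frac{\langle\nabla\psi,\nabla\psi'\rangle}{\psi\psi'}. \]
In $\Omega$ we have $\Hess r=\tanh(r)(g_\Omega-dr^2)$. So the eigenvalues of $\Hess\psi/\psi$ are $\sigma''(r)/\sigma(r)$ and $\tau(r)$, and similarly for $\psi'$. Next, $\sinh r=\langle x,u\rangle$ and $\sinh r'=\langle x,u'\rangle$ for orthogonal unit vectors $u,u'$. The gradient of $\langle x,u\rangle$ on the hyperboloid is $u+\langle x,u\rangle x$, and it follows that $\langle\nabla r,\nabla r'\rangle=\tanh r\tanh r'$. The last entry above is therefore $-\tau(r)\tau(r')$.

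Thus the sectional curvature is bounded above by a negative constant off the branch locus. By continuity the same bound holds everywhere.
\end{proof}

In particular $G_{\mathbf k}$ is a torsion-free, one-ended hyperbolic group, and $\partial G_{\mathbf k}\cong S^{n-1}$.

\section{The critical exponents}\label{sec:proofs}

\subsection{An upper bound independent of the branching}
Fix $n\geq 4$, $m\geq 1$ and $\alpha\in(0,1)$. Put $N=6m$, and carry out the construction of Section \ref{ss:arrangement} with $R=R(\alpha,N)$. We emphasize that these choices precede the choice of $\mathbf k$.

We always take $k_0=1$; the hexagon $D_0$ serves only to provide a basepoint far from the branch locus. For $0\leq j\leq m$ let
\[ Y_j=X_{(k_0,\ldots,k_j,1,\ldots,1)}, \]
and choose $h_j$ so that $Y_j$ has growth at most $h_j$. This number is chosen independently of $k_{j+1},\ldots,k_m$. Since $Y_0=\Hy^n$, we take $h_0=n-1$.

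\begin{prop}\label{prop:upper}
Let $\tilde\ell$ be a geodesic line in $X_{\mathbf k}$ through a point lying over a vertex of $D_j$. If $p>h_j/\alpha$, then the endpoints of $\tilde\ell$ are not $\sim_p$--equivalent in $\partial G_{\mathbf k}$.
\end{prop}
\begin{proof}
We verify the hypotheses of Proposition \ref{prop:transfer} for the map $\pi\co X_{\mathbf k}\to Y_j$ of Lemma \ref{lem:projection}.

Let $V\in\mc V$ have index greater than $j$. By Corollary \ref{cor:arrangement}, the closed $R$--neighborhood of $V$ misses the branch locus of $Y_j\to\Hy^n$. This neighborhood is convex, so each component of its preimage maps to it by a locally isometric homeomorphism. In particular each lift of $V$ to $Y_j$ is closed and locally convex, hence convex. Let $\mc W$ be the family of all these lifts, for all such $V$. Then $\pi$ is a locally isometric covering over $Y_j\setminus|\mc W|$.

Give each lift the type of its image, so that there are at most $N$ types. Suppose two lifts of the same type are joined by a path of length at most $R$. By Corollary \ref{cor:arrangement} they have the same image $V$. The path projects into the $R$--neighborhood of $V$, so the two lifts coincide. Thus $\mc W$ is $(N,R)$--sparse.

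Finally, a vertex of $D_j$ lies on a member of $\mc V$ of index $j$. So it is at distance greater than $R$ from every member of a different index, as are its $\Gamma$--translates. Since $Y_j\to\Hy^n$ is $1$--Lipschitz, the image in $Y_j$ of the given point of $\tilde\ell$ is at distance greater than $R$ from $|\mc W|$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We restate the theorem.
\maintheorem*
\begin{proof}
Take $m=1$, and choose $\alpha$ so that $(n-1)/\alpha<n-1+\epsilon$. Choose $k\geq 3$ with $Q(k)\geq Q$, and let $\mathbf k=(1,k)$. By Proposition \ref{prop:smooth}, $G=G_{\mathbf k}$ is the fundamental group of a closed negatively curved Riemannian $n$--manifold. Proposition \ref{prop:upper}, with $j=0$, gives $\pnz(G)\leq(n-1)/\alpha$. Proposition \ref{prop:building} and Corollary \ref{cor:building} give $\Confdim(\partial G)\geq Q(k)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:clp}]
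Apply Theorem \ref{thm:main} with $n=d+1$, $\epsilon=1$ and $Q=n+1$. Then $\pnz(G)<\Confdim(\partial G)$, and the three assertions follow in turn from parts (2), (3) and (4) of Theorem \ref{thm:known}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:stages}}
Here we use all of the hexagons.
\stages*
\begin{proof}
Take $\alpha=1/2$, and fix $p_0>h_0/\alpha$. Suppose that $k_0,\ldots,k_{j-1}$ and $p_0,\ldots,p_{j-1}$ have been chosen. Choose $k_j\geq 3$ with $Q(k_j)>p_{j-1}$. This determines $Y_j$, and we choose $h_j$ and then $p_j>\max\{p_{j-1},h_j/\alpha\}$. After $m$ steps we have a tuple $\mathbf k$. Let $G=G_{\mathbf k}$, and give $M_{\mathbf k}$ the metric of Proposition \ref{prop:smooth}.

For $1\leq j\leq m$, let $B_j\subset X_{\mathbf k}$ be a component of the preimage of $D_j$. By Proposition \ref{prop:building} there is a geodesic line in $B_j$ through a vertex; let $\xi_j,\eta_j$ be its endpoints. If $i<j$, then $p_i<Q(k_j)$, so $\xi_j\sim_{p_i}\eta_j$ by Corollary \ref{cor:building}. On the other hand $\xi_j\not\sim_{p_j}\eta_j$ by Proposition \ref{prop:upper}. So the relations are pairwise distinct, and $\sim_{p_j}$ has more than one class for $j\geq 1$. The same is true of $\sim_{p_0}$, by Proposition \ref{prop:upper} with $j=0$.
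\end{proof}

\end{document}
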